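\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp logarithmic fluctuations for internal DLA in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In internal diffusion limited aggregation, random walks leave the origin of $\Z^2$ one at a time, and each settles at the first vacant site it finds. The cluster formed by $\pi r^2$ walks is known to lie within $O(\log r)$ of the disk of radius $r$, while the known lower bound on the error has order $\sqrt{\log r}$. We close this gap and find the constant: the inner and outer errors are both $(\pi^{-1/2}+o(1))\log r$ in probability. Almost surely, their ratios to $\log r$ have limit superior $\sqrt{2/\pi}$. The proof resembles a method of Damron, Houdr\'e, and \"Ozdemir from first-passage percolation. We represent each error as an extremum of polynomially many local statistics, and compare all of these at once with Gaussian variables.
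\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is internal diffusion limited aggregation (IDLA) on $\Z^2$, which we regard as a subset of $\mathbb{C}$. Let $X^1,X^2,\dots$ be independent simple random walks started at $0$. Put $A(0)=\emptyset$ and, for $k\ge1$,
\[
\sigma_k=\min\{t\ge 0: X^k_t\notin A(k-1)\},\qquad A(k)=A(k-1)\cup\{X^k_{\sigma_k}\}.
\]
We write $B(z,t)$ for the open disk in $\mathbb{C}$ with center $z$ and radius $t$, and $B(t)=B(0,t)$. The disk with area $n$ has radius $r_n=\sqrt{n/\pi}$, and the \textit{outer} and \textit{inner errors} of the cluster are
\begin{equation}\label{eq:errors}
\delta_O(n)=\max_{x\in A(n)}|x|-r_n,\qquad \delta_I(n)=r_n-\min_{x\in\Z^2\setminus A(n)}|x|.
\end{equation}
Comparing areas shows that both are at least $-1$.

Our goal is to find the size of these errors. The model goes back to Meakin--Deutch \cite{MD} and Diaconis--Fulton \cite{DF}. Lawler, Bramson, and Griffeath \cite{LBG} proved that the errors are $o(r_n)$, and Lawler \cite{L95} improved this to $r_n^{1/3}$ times a power of $\log r_n$. The upper bound $O(\log r_n)$ is due to Jerison--Levine--Sheffield \cite{JLS12} and Asselah--Gaudilli\`ere \cite{AG13a,AG13b}. In the other direction, Asselah and Gaudilli\`ere \cite{AG14} obtained a lower bound of order $\sqrt{\log r_n}$. For the model in dimensions three and higher, this matches the upper bounds of \cite{AG13b,JLS13}. In the plane it does not, and to our knowledge the order of the errors has remained open.

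Logarithmic growth is supported by simulations \cite{FL}. It is also suggested by the theorem of \cite{JLS14} that the fluctuations of the cluster, integrated against a fixed smooth function, converge to a variant of the Gaussian free field. Such a limit theorem describes boundedly many scales, whereas the extremes in \eqref{eq:errors} are built from all scales between $1$ and $r_n$. Our main result identifies these extremes to first order.

\begin{theorem}\label{main}
There is a constant $C$ such that, with probability tending to one as $n\to\infty$,
\[
\left|\delta_O(n)-\frac{\log r_n}{\sqrt\pi}\right|\le C(\log r_n)^{9/10}
\quad\text{and}\quad
\left|\delta_I(n)-\frac{\log r_n}{\sqrt\pi}\right|\le C(\log r_n)^{9/10}.
\]
\end{theorem}

\begin{remark}
In particular, the width $\delta_O(n)+\delta_I(n)$ of the annulus containing the boundary is $(\pi^{-1/2}+o(1))\log n$ in probability. We do not claim that the exponent $9/10$ is optimal, and our method does not give the second-order term.
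\end{remark}

The strategy has a parallel in the work of Damron, Houdr\'e, and \"Ozdemir \cite{DHO} on the first-passage time across a square. They use a confinement estimate to write that time as a minimum of polynomially many cylinder times. Each of these is, conditionally, a long sum of independent terms, and can be replaced by a normal variable so accurately that the whole family can be replaced at once. What remains is a question about Gaussian extremes. Our proof has three similar steps, with short arcs of the circle in the role of the cylinders. Two things differ. First, our confinement estimate has to show that the boundary above every arc stays within $o(\log r_n)$ of its average height. The estimates of \cite{JLS12} pass between inner and outer errors at the cost of constant factors, which we cannot afford. Second, the arc heights are logarithmically correlated, while cylinder times are independent. We therefore use an interpolation argument in place of the total variation coupling of \cite{DHO}.

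Our test functions also have predecessors. A Green's function with its pole at a vacant site appears in \cite{LBG}. Martingales built from functions with a pole near the boundary, and their combination with a bound on thin tentacles, are from \cite{JLS12}.

Letting the time vary as well as the arc, we obtain the best constant in the almost sure upper bounds of \cite{AG13b,JLS12}. It exceeds the typical one by a factor $\sqrt2$.

\begin{theorem}\label{limsup}
Almost surely,
\[
\limsup_{n\to\infty}\frac{\delta_O(n)}{\log r_n}=\limsup_{n\to\infty}\frac{\delta_I(n)}{\log r_n}=\sqrt{\frac2\pi}.
\]
\end{theorem}

\subsection{Outline of the paper}
In Sec.~\ref{sec:confinement}, we define the height of the cluster above an arc, and show in Prop.~\ref{prop:conf} that the two errors are close to the extreme heights. Sec.~\ref{sec:heights} studies the heights themselves. We compute covariances in Sec.~\ref{sec:cov}, replace the heights by sums of independent variables in Sec.~\ref{sec:indep}, and estimate the extremes of these sums in Sec.~\ref{sec:extremes}. Both theorems are deduced in Sec.~\ref{sec:proofs}. The appendix contains the two facts about Gaussian maxima used in Sec.~\ref{sec:extremes}.

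\section{Arc heights and confinement of the boundary}\label{sec:confinement}

We rely on three known estimates. The first two are \cite[Thm.~1]{JLS12} and \cite[Lem.~A]{JLS12}. For each $\gamma>0$ there is $K_\gamma$ such that, for all large $k$,
\begin{equation}\label{eq:JLS}
\PP\big(\Z^2\cap B(r_k-K_\gamma\log r_k)\subset A(k)\subset B(r_k+K_\gamma\log r_k)\big)\ge1-r_k^{-\gamma}.
\end{equation}
Also, there are $b,c_0,C_0>0$ such that for all $n$, all $m\ge2$, and all $z\in\Z^2$ with $|z|>m$,
\begin{equation}\label{eq:tentacle}
\PP\big(z\in A(n),\ \#(A(n)\cap B(z,m))\le bm^2\big)\le C_0e^{-c_0m^2/\log m}.
\end{equation}
The third is Freedman's inequality \cite{F}. If a martingale $(M_t)$ starts at $0$, has increments bounded in absolute value by $\varepsilon$, and has predictable quadratic variation $\br{M}_t$, then for $s,V>0$,
\begin{equation}\label{eq:freedman}
\PP\big(|M_t|\ge s\text{ and }\br{M}_t\le V\text{ for some }t\big)\le2\exp\left(-\frac{s^2}{2(V+\varepsilon s)}\right).
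\end{equation}

Throughout, $R$ is a large real number, $K=K_{10}+1$, and
\[
\Lambda=\log R,\qquad L=\Lambda^{4/5},\qquad w=K\Lambda,\qquad \ell=\Lambda^4 .
\]
We consider the times in $\mathcal N=\{n: R\le r_n\le2R\}$ and the directions in $\Theta=\{e^{2\pi ij/J}:0\le j<J\}$, where $J=\lceil R/\ell\rceil$. The constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, are absolute. All estimates are asserted for large $R$.

If $r_k\ge\sqrt R$, put $r_k^\pm=r_k\pm w$. Otherwise put $r_k^-=0$ and $r_k^+=2\sqrt R$. Let $\tau_k^\pm$ be the first time $X^k$ is outside $B(r_k^\pm)$, and define
\[
\mathsf A=\left\{\Z^2\cap B(r_k^-)\subset A(k-1)\text{ and }A(k)\subset B(r_k^+)\text{ for all }1\le k\le4\pi R^2\right\}.
\]
By \eqref{eq:JLS}, a union bound, and (for small $k$) monotonicity of $A(k)$, we have $\PP(\mathsf A^c)\le R^{-2}$. On $\mathsf A$, we have $\tau_k^-\le\sigma_k\le\tau_k^+$ for all these $k$, and $|\delta_O(n)|,|\delta_I(n)|\le w$ for $n\in\mathcal N$.

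For functions on $\Z^2$, write
\[
\Delta f(x)=\frac14\sum_{x'\sim x}(f(x')-f(x)),\qquad
\Gamma(f,g)(x)=\frac14\sum_{x'\sim x}(f(x')-f(x))(g(x')-g(x)),
\]
and $\Gamma f=\Gamma(f,f)$. Let $u_n(x)=\#\{(k,t):k\le n,\ t<\sigma_k,\ X^k_t=x\}$, which vanishes off $A(n)$. Set
\begin{equation}\label{eq:M}
M_n(f)=\sum_{x\in A(n)}f(x)-nf(0)-\sum_xu_n(x)\Delta f(x).
\end{equation}
This is the sum of $f(x')-f(x)-\Delta f(x)$ over all steps $x\to x'$ made by the first $n$ walks before they settle. Revealing these steps one at a time, we see that it is the final value of a martingale with predictable quadratic variation at most $\sum_xu_n(x)\Gamma f(x)$.

Our test functions are built from the potential kernel $a$ of the walk. It satisfies $\Delta a=\mathbf 1_{\{0\}}$ and $a(x)=\frac2\pi\log|x|+\kappa+O(|x|^{-2})$ for a constant $\kappa$; see \cite[Sec.~4.4]{LL}. For $\zeta\in\mathbb C$, choose a probability measure $\mu_\zeta$ with mean $\zeta$ on the corners of a lattice square containing $\zeta$. This is a point mass when $\zeta\in\Z^2$. Let $a_\zeta(x)=\sum_{x'}\mu_\zeta(x')a(x-x')$, so that $\Delta a_\zeta=\mu_\zeta$. Write $Q_x$ for the unit square centered at $x$, and $\br y=\max\{1,|y|\}$ for $y\in\mathbb C$. In a Taylor expansion of the logarithm the linear terms average to zero, and so
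\begin{equation}\label{eq:a}
a_\zeta(x)=\kappa+\frac2\pi\int_{Q_x}\log|y-\zeta|\,dy+O(\br{x-\zeta}^{-2}).
\end{equation}
When $|x-\zeta|\ge3$, the integral may be replaced by $\log|x-\zeta|$.

For $R/2\le|\zeta|\le3R$ and $1\le h\le\ell$, let $\zeta^*=(1+h/|\zeta|)\zeta$ and $\rho=\sqrt{|\zeta||\zeta^*|}$. The poles $\zeta,\zeta^*$ are at distance $h$ and are inverse points for the circle of radius $\rho$. Define
\begin{equation}\label{eq:phi}
\phi(y)=\phi_{\zeta,h}(y)=\frac1{\pi h}\log\frac{|\zeta||y-\zeta^*|}{\rho|y-\zeta|}
=\frac1{2\pi h}\log\left(1+\frac{h(\rho^2-|y|^2)}{|\zeta^*||y-\zeta|^2}\right).
\end{equation}
This is a multiple of the Green's function of $B(\rho)$ with pole $\zeta$. It is positive in $B(\rho)$, nonpositive outside, and harmonic in $B(|\zeta|)$. Moreover,
\begin{equation}\label{eq:phifacts}
\phi(0)=\frac1{2\pi h}\log\left(1+\frac h{|\zeta|}\right),\qquad
\int_{B(\rho)}\phi=\frac{\rho^2-|\zeta|^2}{2h}=\frac{|\zeta|}2 ,
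\end{equation}
and $\phi$ is locally the real part of a holomorphic function with derivative
\begin{equation}\label{eq:phiprime}
\frac{\zeta/|\zeta|}{\pi(y-\zeta)(y-\zeta^*)}.
\end{equation}
Its lattice version is
\[
\psi=\psi_{\zeta,h}=\frac{a_{\zeta^*}-a_\zeta}{2h}-\phi(0),\qquad\text{for which}\quad \Delta\psi=\frac{\mu_{\zeta^*}-\mu_\zeta}{2h}.
\]
By \eqref{eq:a},
\begin{equation}\label{eq:psiphi}
\psi(x)=\int_{Q_x}\phi+O\left(h^{-1}\br{x-\zeta}^{-2}+h^{-1}\br{x-\zeta^*}^{-2}\right),
\end{equation}
and the integral may be replaced by $\phi(x)$ if $x$ is at distance at least $3$ from both poles. It follows that for all neighbors $x\sim x'$,
\begin{equation}\label{eq:grad}
|\psi(x')-\psi(x)|\le\frac C{\br{x-\zeta}\br{x-\zeta^*}}\le\frac{2C}h .
\end{equation}
Indeed, let $d_1\le d_2$ be the two factors in the denominator, so that $h/2\le d_2\le2hd_1$. If $d_1\le5$, the left side is $O(1/h)$ and $d_1d_2=O(h)$. If $d_1>5$, use \eqref{eq:phiprime}, \eqref{eq:psiphi}, and $1/(hd_1^2)\le2/(d_1d_2)$.

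For $n\in\mathcal N$ and $\theta\in\Theta$, we define the \textit{height} of the cluster above the arc at $\theta$ by
\[
H_n(\theta)=M_n(\psi^{n,\theta}),\qquad\text{where }\psi^{n,\theta}=\psi_{(r_n+\ell)\theta,\,\ell}.
\]
Roughly, this is an average of the radial displacement of the boundary over a length $\ell$. The purpose of this section is to prove the following.

\begin{proposition}\label{prop:conf}
With probability at least $1-4R^{-2}$, for all $n\in\mathcal N$,
\[
\Big|\delta_O(n)-\max_{\theta\in\Theta}H_n(\theta)\Big|\le C\Lambda^{9/10}
\quad\text{and}\quad
\Big|\delta_I(n)+\min_{\theta\in\Theta}H_n(\theta)\Big|\le C\Lambda^{9/10}.
\]
\end{proposition}

We need three lemmas. The first relates the martingales to the set $\widetilde A(n)=\bigcup_{x\in A(n)}Q_x$.

\begin{lemma}\label{lem:geometry}
Suppose $\mathsf A$ occurs and $n\in\mathcal N$.
\begin{enumerate}
\item If $r_n+3w\le|\zeta|\le r_n+\ell$ and $1\le h\le\ell$, then $\phi=\phi_{\zeta,h}$ is positive on $\widetilde A(n)$, and
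\begin{align}
M_n(\psi_{\zeta,h})&=\int_{\widetilde A(n)}\phi-n\phi(0)+O(\Lambda/h),\label{eq:Mint}\\
\int_{B(t)}\phi-n\phi(0)&=t-r_n+O(w\ell/R)\qquad\text{if }|t-r_n|\le2w.\label{eq:meanvalue}
\end{align}
\item If $z\in\Z^2\setminus A(n)$ and $||z|-r_n|\le3w$, then $M_n(\psi_{z,L})\le|z|-r_n+L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For either kind of test function, summing \eqref{eq:psiphi} over $A(n)\subset B(3R)$ and using $\psi(0)=\phi(0)+O(h^{-1}R^{-2})$ gives
\begin{equation}\label{eq:sumint}
\sum_{x\in A(n)}\psi(x)-n\psi(0)=\int_{\widetilde A(n)}\phi-n\phi(0)+O(\Lambda/h).
\end{equation}
In case (1), we have $\widetilde A(n)\subset B(\rho)$ and $\Delta\psi=0$ on $A(n)$. This proves positivity and \eqref{eq:Mint}. By the mean value property, the left side of \eqref{eq:meanvalue} is $\pi(t^2-r_n^2)\phi(0)$, and \eqref{eq:phifacts} finishes this case.

In case (2), no step is made from the vacant site $z$. Thus $\sum_xu_n(x)\Delta\psi(x)\ge0$, whether or not the second pole has been visited, and $M_n(\psi)$ is at most the expression in \eqref{eq:sumint}. The integral of $\phi$ over any set is at most its integral over $B(\rho)$. Using \eqref{eq:phifacts} and $\log(1+s)\ge s-s^2/2$, we find
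\[
M_n(\psi)\le\frac{|z|}2-\frac{r_n^2}{2|z|}+\frac{r_n^2L}{4|z|^2}+O(\Lambda/L)\le|z|-r_n+\frac L2+O(\Lambda^{1/5}).\qedhere
\]
\end{proof}

Next we bound $u_n$. Let $G_t(x)$ be the expected number of visits to $x$ by a walk from $0$ before it leaves $B(t)$. With $\log_+=\max\{\log,0\}$ and $r_s=\sqrt{s/\pi}$ for real $s$, put
\[
v_n^\pm(x)=\sum_{k=1}^nG_{r_k^\pm}(x),\qquad V_n(y)=\frac2\pi\int_0^n\log_+\frac{r_s}{|y|}\,ds,\qquad D_n(x)=w+(r_n-|x|)_+ .
\]

\begin{lemma}\label{lem:visits}
For $n\in\mathcal N$, we have $\sum_xv_n^\pm(x)\le CR^4$ and $\int V_n\le CR^4$. If $|x|\ge R/2$ and $y\in Q_x$, then
\begin{equation}\label{eq:v}
|v_n^\pm(x)-V_n(y)|\le CwD_n(x)\quad\text{and}\quad V_n(y)\le CD_n(x)^2 .
\end{equation}
There is an event $\mathsf B$ with $\PP(\mathsf B^c)\le R^{-2}$ such that on $\mathsf A\cap\mathsf B$, for all $n\in\mathcal N$,
\begin{equation}\label{eq:u}
u_n(x)\le CD_n(x)^2\ \text{ for }|x|\ge R/2,\qquad\text{and}\qquad\sum_{|x|<R/2}u_n(x)\le CR^4 .
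\end{equation}
\end{lemma}

\begin{proof}
The expected exit time from $B(t)$ is at most $(t+1)^2$, and $\frac2\pi\int\log_+(t/|y|)\,dy=t^2$. This gives the first two bounds.

Let $\tau$ be the exit time from $B(t)$. For $R/2\le|x|<t$, symmetry of the Green's function and optional stopping yield
\[
G_t(x)=\EE_xa(X_\tau)-a(x)=\frac2\pi\log\frac t{|x|}+O(1/R).
\]
So for $|x|\ge R/2$ and $y\in Q_x$, we have $G_{r_k^\pm}(x)=\frac2\pi\log_+(r_k/|y|)+O(w/R)$. Both $G_{r_k^\pm}(x)$ and $\log_+(r_k/|y|)$ vanish unless $r_k>|x|-w$. At most $CRD_n(x)$ indices $k\le n$ satisfy this condition, and for them the logarithm is at most $CD_n(x)/R$. Replacing the monotone sum over $k$ by an integral costs $O(1)$, and we obtain \eqref{eq:v}.

Fix $x\in B(3R)$, and let $N_k$ count the visits of $X^k$ to $x$ before $\tau_k^+$. These variables are independent. Given $N_k>0$, the variable $N_k$ is geometric with a mean $g\le C\Lambda$, by the logarithmic growth of $a$. If $\lambda\le1/(2g)$, the exponential moment of this geometric law is
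\[
\frac1{1-g(1-e^{-\lambda})}\le1+2g\lambda .
\]
Hence $\EE e^{\lambda N_k}\le\exp(2\lambda\EE N_k)$ for $\lambda=c/\Lambda$. By Markov's inequality, $\sum_{k\le n}N_k\le2v_n^+(x)+C\Lambda^2$ except with probability $R^{-7}$, provided $C$ is large. Let $\mathsf B$ be the event that this holds for all $n\in\mathcal N$ and $x\in B(3R)$. On $\mathsf A$, we have $u_n(x)\le\sum_{k\le n}N_k$, so \eqref{eq:u} follows from the bounds on $v_n^+$.
\end{proof}

The last lemma shows that moving the poles from distance $\ell$ to the boundary itself changes the martingale very little.

\begin{lemma}\label{lem:compare}
Let $n\in\mathcal N$, $\theta\in\Theta$, and $L\le h\le\ell$. If $||\zeta|-r_n|\le3w$ and $|\zeta-r_n\theta|\le10\ell$, then
\[
\PP\big(\mathsf A\cap\mathsf B\cap\{|M_n(\psi_{\zeta,h})-H_n(\theta)|>L\}\big)\le2\exp(-\Lambda^{11/10}/3).
\]
\end{lemma}

\begin{proof}
The difference equals $M_n(f)$, where $f=\psi_{\zeta,h}-\psi^{n,\theta}$. By \eqref{eq:grad}, the increments of the corresponding martingale are $O(1/L)$. We claim that
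\begin{equation}\label{eq:QV}
\sum_xu_n(x)\Gamma f(x)\le\Lambda^{1/2}\quad\text{on }\mathsf A\cap\mathsf B .
\end{equation}
Given this, the lemma is \eqref{eq:freedman} with $s=L$ and $V=\Lambda^{1/2}$.

For $x\in A(n)$, write $d=\br{x-\zeta}$ and $d^*=\br{x-\zeta^*}$, and note that $D_n(x)\le4w+d$. We first sum over $d\le30\ell$. From \eqref{eq:grad}, \eqref{eq:u}, and $\max\{d,d^*\}\ge h/2$,
\[
\sum_{d\le30\ell}u_n\,\Gamma\psi_{\zeta,h}\le C\sum_{d\le30\ell}\frac{w^2+d^2}{(dd^*)^2}\le C\left(\frac{w^2}{h^2}+1\right)\log\ell\le C\Lambda^{2/5}\log\Lambda .
\]
The poles of $\psi^{n,\theta}$ are at distance at least $\ell/2$ from $A(n)$. So the same sum for $\psi^{n,\theta}$ has $O(\ell^2)$ terms, each of size $O(\ell^2\cdot\ell^{-4})$, and is $O(1)$.

Now take $d>30\ell$. All four poles are within $12\ell$ of $\zeta$. Also $|\zeta/|\zeta|-\theta|\le C\ell/R\le C\ell/d$. Thus the derivatives \eqref{eq:phiprime} associated with the two test functions differ by $O(\ell d^{-3})$ near $x$. Adding the error from \eqref{eq:psiphi} gives
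\[
\Gamma f(x)\le C(\ell^2d^{-6}+L^{-2}d^{-4}).
\]
Where $|x|\ge R/2$, we have $u_n(x)\le Cd^2$, and these sites contribute at most $C(1+\Lambda/L^2)$. Where $|x|<R/2$, we have $\Gamma f\le CR^{-4}$, and these sites contribute $O(1)$ by \eqref{eq:u}. The total is $O(\Lambda^{2/5}\log\Lambda)$, which proves \eqref{eq:QV}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:conf}]
Let $m=C_*\Lambda^{9/10}$, where the constant $C_*$ is chosen below. For $z\ne0$ and a given $n$, write $\hat z=(r_n+3w)z/|z|$. We work on the part of $\mathsf A\cap\mathsf B$ where the following hold for all $n\in\mathcal N$, all $\theta\in\Theta$, and all $z\in\Z^2$ with $||z|-r_n|\le3w$.
\begin{enumerate}
\item[(a)] If $(\zeta,h)$ is $(z,L)$ or $(\hat z,\Lambda)$, and $|\zeta-r_n\theta|\le10\ell$, then $|M_n(\psi_{\zeta,h})-H_n(\theta)|\le L$.
\item[(b)] If $z\in A(n)$, then $\#(A(n)\cap B(z,m))>bm^2$.
\end{enumerate}
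There are $O(R^5)$ conditions here. By Lem.~\ref{lem:compare} and \eqref{eq:tentacle}, our event has probability at least $1-4R^{-2}$. Fix an outcome in it and $n\in\mathcal N$, and abbreviate $r=r_n$.

We have $B(r-\delta_I(n)-1)\subset\widetilde A(n)\subset B(r+\delta_O(n)+1)$. Applying Lem.~\ref{lem:geometry}(1) to $\psi^{n,\theta}$, we get
\begin{equation}\label{eq:easy}
-\delta_I(n)-2\le H_n(\theta)\le\delta_O(n)+2\quad\text{for all }\theta\in\Theta .
\end{equation}
This is one direction of each inequality in the proposition. It also shows that $|H_n(\theta)|\le w+2$.

Next, a vacant site has modulus at least $r-w$. So Lem.~\ref{lem:geometry}(2) and (a) imply that
\begin{equation}\label{eq:holes}
\text{if }x\in\Z^2\setminus A(n),\ |x|\le r+3w,\text{ and }|x-r\theta|\le10\ell,\text{ then }|x|\ge r+H_n(\theta)-2L .
\end{equation}
Any point $x$ with $||x|-r|\le3w$ is within $3w+2\pi\ell\le7\ell$ of $r\theta$ for some $\theta\in\Theta$. Taking $x$ to be a vacant site nearest to the origin gives $\delta_I(n)\le-\min_\theta H_n(\theta)+2L$, which completes the inner estimate.

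For the outer estimate, let $z\in A(n)$ have maximal modulus, and choose $\theta\in\Theta$ with $|z-r\theta|\le7\ell$. Put
\[
t=r+H_n(\theta)-2L-1,\qquad\phi=\phi_{\hat z,\Lambda},
\]
so that $|t-r|\le2w$. By \eqref{eq:holes}, the set $\widetilde A(n)$ contains every point of $B(t)$ within distance $\ell$ of $z$. It also contains $B(r-w-1)$. On the annulus $||y|-r|\le2w$, we have $\rho-|y|\asymp\Lambda$ and $|y-\hat z|\ge w$, so the second formula in \eqref{eq:phi} gives
\begin{equation}\label{eq:poisson}
\phi(y)\asymp\frac\Lambda{|y-\hat z|^2}.
\end{equation}
The set $B(t)\setminus\widetilde A(n)$ lies in this annulus, at distance at least $\ell/2$ from $\hat z$. Therefore
\[
\int_{B(t)\setminus\widetilde A(n)}\phi\le\frac{C\Lambda^2}\ell\le1 .
\]

Suppose that $|z|>t+m+1$. The squares $Q_x$ with $x\in A(n)\cap B(z,m)$ then lie outside $B(t)$, inside the annulus, and within $5w$ of $\hat z$. By (b) and \eqref{eq:poisson}, the integral of $\phi$ over them is at least $cbm^2/\Lambda=cbC_*^2L$, where $c$ does not depend on $C_*$. Since $\phi$ is positive on the rest of $\widetilde A(n)$, Lem.~\ref{lem:geometry}(1) yields
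\[
M_n(\psi_{\hat z,\Lambda})\ge t-r+cbC_*^2L-C=H_n(\theta)+(cbC_*^2-2)L-C-1 .
\]
If we choose $C_*$ with $cbC_*^2\ge4$, this contradicts (a). Hence $|z|\le t+m+1$, and so $\delta_O(n)\le H_n(\theta)+m$.
\end{proof}

\section{Asymptotics for arc heights}\label{sec:heights}

The sites at which the walks settle are dependent, but their exit points from deterministic disks are not. For $n\in\mathcal N$ and $\theta\in\Theta$, we will approximate $H_n(\theta)$ by
\begin{equation}\label{eq:S}
S_n(\theta)=\sum_{k=1}^n\left[\psi^{n,\theta}\big(X^k_{\tau_k^-}\big)-\psi^{n,\theta}(0)\right].
\end{equation}
On $\Z^2\cap B(r_n+w+2)$, the function $\psi^{n,\theta}$ is discrete harmonic. It is also $O(1/\ell)$ there, by \eqref{eq:psiphi} and the first formula in \eqref{eq:phi}. The terms of \eqref{eq:S} are therefore independent, centered, and $O(1/\ell)$. For $n\le n'$, optional stopping gives
\begin{equation}\label{eq:covformula}
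\Cov\big(S_n(\theta),S_{n'}(\theta')\big)=\sum_xv_n^-(x)\,\Gamma(\psi^{n,\theta},\psi^{n',\theta'})(x).
\end{equation}

\subsection{Covariances}\label{sec:cov}

We estimate this sum together with its analogue for $v_n^+$.

\begin{lemma}\label{lem:cov}
For $n\le n'$ in $\mathcal N$, for $\theta,\theta'\in\Theta$, and for either sign,
\[
\sum_xv_n^\pm(x)\,\Gamma(\psi^{n,\theta},\psi^{n',\theta'})(x)=\frac1{2\pi}\log\frac R{\ell+|r_n\theta-r_{n'}\theta'|}+O(1).
\]
\end{lemma}

\begin{proof}
Write $\psi,\psi'$ for the two test functions and $\phi,\phi'$ for their continuum versions. We first show that
\begin{equation}\label{eq:riemann}
\sum_xv_n^\pm(x)\Gamma(\psi,\psi')(x)=\frac12\int V_n\,\nabla\phi\cdot\nabla\phi'+O(1).
\end{equation}
Split the integral over the squares $Q_x$. Only $x\in B(r_n+w)$ contribute to either side. If $|x|<R/2$, all discrete and continuum gradients are $O(R^{-2})$, so by Lem.~\ref{lem:visits} these sites contribute $O(1)$ to both sides.

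For the other sites, let $D=D_n(x)$, $d=|x-(r_n+\ell)\theta|$, and $d'=|x-(r_{n'}+\ell)\theta'|$. Then $d,d'\ge(\ell+D)/2$. By \eqref{eq:phiprime}, the first and second derivatives of $\phi$ near $x$ are $O(d^{-2})$ and $O(d^{-3})$. Together with \eqref{eq:psiphi}, this shows that for $y\in Q_x$ and a unit lattice vector $e$,
\[
\psi(x+e)-\psi(x)=e\cdot\nabla\phi(y)+O(\ell^{-1}d^{-2}).
\]
The same holds for $\psi'$ with $d'$. Using \eqref{eq:v}, we find that the error in \eqref{eq:riemann} at the site $x$ is at most
\[
C\,\frac{wD+D^2/\ell}{(dd')^2}\le\frac{Cw}{\ell\,dd'} .
\]
These errors sum to $O(w\Lambda/\ell)$, which proves \eqref{eq:riemann}.

The function $F=(\phi-\phi(0))(\phi'-\phi'(0))$ vanishes at $0$, and its Laplacian in $B(r_n+\ell)$ is $2\nabla\phi\cdot\nabla\phi'$. By Green's formula, its mean over the circle of radius $r_s\le r_n$ equals $\frac1\pi\int\log_+(r_s/|y|)\,\nabla\phi\cdot\nabla\phi'\,dy$. Integrating over $s\in[0,n]$ gives
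\[
\frac12\int V_n\,\nabla\phi\cdot\nabla\phi'=\int_{B(r_n)}F .
\]
To compute the right side, use the expansion
\[
\phi(y)-\phi(0)=\frac1{\pi\ell}\int_{r_n+\ell}^{r_n+2\ell}\re\sum_{j\ge1}\frac{(y\bar\theta)^j}{t^{j+1}}\,dt
\]
and its analogue for $\phi'$. Terms of different degree are orthogonal on $B(r_n)$, and
\[
\int_{B(r_n)}\re\big[(y\bar\theta)^j\big]\re\big[(y\bar\theta')^j\big]\,dy=\frac{\pi r_n^{2j+2}}{2(j+1)}\re\big[(\bar\theta\theta')^j\big].
\]
So $\int_{B(r_n)}F$ is the average, over $t\in[r_n+\ell,r_n+2\ell]$ and $t'\in[r_{n'}+\ell,r_{n'}+2\ell]$, of
\[
\frac{|\omega|}{2\pi}\re\sum_{j\ge1}\frac{\omega^j}{j+1},\qquad\text{where }\omega=\frac{r_n^2}{tt'}\,\bar\theta\theta' .
\]
The series differs from $-\log(1-\omega)$ by at most $1$. Since $1-|\omega|\le|1-\omega|\le2$, the whole expression is $-\frac1{2\pi}\log|1-\omega|+O(1)$. Finally, $|\omega|\ge1/3$ and $1-|\omega|\asymp(\ell+r_{n'}-r_n)/R$, so
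\[
|1-\omega|=\sqrt{(1-|\omega|)^2+|\omega||\theta-\theta'|^2}\asymp\frac{\ell+|r_n\theta-r_{n'}\theta'|}R .\qedhere
\]
\end{proof}

\subsection{Reduction to independent sums}\label{sec:indep}

We can now restate Prop.~\ref{prop:conf} in terms of the sums \eqref{eq:S}.

\begin{proposition}\label{prop:indep}
With probability at least $1-R^{-1}$, for all $n\in\mathcal N$,
\[
\Big|\delta_O(n)-\max_{\theta\in\Theta}S_n(\theta)\Big|\le C\Lambda^{9/10}
\quad\text{and}\quad
\Big|\delta_I(n)-\max_{\theta\in\Theta}(-S_n(\theta))\Big|\le C\Lambda^{9/10}.
\]
\end{proposition}

\begin{proof}
Fix $n$ and $\theta$, and let $\psi=\psi^{n,\theta}$. For $k\le n$, define
\[
\sigma_k'=\min\{\max\{\sigma_k,\tau_k^-\},\tau_k^+\},\qquad\eta_k=\psi\big(X^k_{\sigma_k'}\big)-\psi\big(X^k_{\tau_k^-}\big).
\]
On $\mathsf A$, we have $\sigma_k'=\sigma_k$, and the last term of \eqref{eq:M} vanishes. Thus $H_n(\theta)=S_n(\theta)+\sum_{k\le n}\eta_k$ on $\mathsf A$.

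Let $\mathcal F_k$ be generated by the first $k$ walks. Given $\mathcal F_{k-1}$, the time $\sigma_k'$ is a stopping time for $X^k$ lying between $\tau_k^-$ and $\tau_k^+$. By optional stopping, $\EE[\eta_k\mid\mathcal F_{k-1}]=0$ and
\[
\EE[\eta_k^2\mid\mathcal F_{k-1}]\le\sum_x\big(G_{r_k^+}(x)-G_{r_k^-}(x)\big)\Gamma\psi(x).
\]
The sum of these bounds over $k\le n$ is $\sum_x(v_n^+-v_n^-)\Gamma\psi$, which is $O(1)$ by Lem.~\ref{lem:cov}. Also $|\eta_k|\le C/\ell$. So \eqref{eq:freedman} gives $\PP(|\sum_k\eta_k|\ge L)\le2e^{-cL^2}$. A union bound over the $O(R^3)$ pairs $(n,\theta)$ and Prop.~\ref{prop:conf} complete the proof.
\end{proof}

\subsection{Extremes of the independent sums}\label{sec:extremes}

We treat a fixed time ($q=1$) and a range of times ($q=2$) together. Let
\[
\mathcal N_1=\{\lceil\pi R^2\rceil\},\qquad\mathcal N_2=\mathcal N\cap\{\lceil\pi k^2\rceil:k\in\mathbb N\}.
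\]

\begin{proposition}\label{prop:extremes}
For $q\in\{1,2\}$,
\begin{equation}\label{eq:upper}
\PP\left(\max_{n\in\mathcal N_q,\,\theta\in\Theta}|S_n(\theta)|\ge\sqrt{q/\pi}\,\Lambda+\sqrt\Lambda\right)\le2e^{-\sqrt\Lambda},
\end{equation}
and, for either sign,
\begin{equation}\label{eq:lower}
\lim_{R\to\infty}\PP\left(\max_{n\in\mathcal N_q,\,\theta\in\Theta}\big(\pm S_n(\theta)\big)\le\sqrt{q/\pi}\,\Lambda-\sqrt\Lambda\right)=0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:covformula} and Lem.~\ref{lem:cov}, we have $\Var S_n(\theta)=\frac1{2\pi}(\Lambda-\log\ell)+O(1)$. Apply \eqref{eq:freedman} with this value of $V$, with $\varepsilon=C/\ell$, and with $s=\sqrt{q/\pi}\,\Lambda+\sqrt\Lambda$. Since $V+\varepsilon s\le\Lambda/(2\pi)$,
\[
\PP(|S_n(\theta)|\ge s)\le2e^{-\pi s^2/\Lambda}\le2R^{-q}e^{-\sqrt\Lambda}.
\]
There are at most $R^q$ pairs $(n,\theta)$, so \eqref{eq:upper} follows.

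For \eqref{eq:lower}, let $N=\lfloor R/(4\ell)\rfloor$, and for $0\le j<N$ put
\[
\theta_j=e^{2\pi ij/J}\in\Theta,\qquad n_j=\big\lceil\pi\lceil R+j\ell\rceil^2\big\rceil\in\mathcal N_2 .
\]
We define a vector $S$ indexed by $\{0,\dots,N-1\}^q$. If $q=1$, its coordinates are $\pm S_{\lceil\pi R^2\rceil}(\theta_j)$. If $q=2$, they are $\pm S_{n_j}(\theta_{j'})$. In both cases, the points $r_n\theta$ attached to distinct indices $u,v$ are at distance $\asymp\ell|u-v|$. Lem.~\ref{lem:cov} then gives
\[
2\pi\Cov(S_u,S_v)=\log N-\log\max\{1,|u-v|\}+O(1).
\]
Let $Y$ be the centered Gaussian vector with the same covariance. We apply Thm.~\ref{thm:DRZ} to $\sqrt{2\pi}\,Y$. As $\log N=\Lambda-O(\log\Lambda)$, it shows that $\max_uY_u\ge\sqrt{q/\pi}\,\Lambda-C\log\Lambda$ with probability tending to one.

The vector $S$ is a sum of independent centered vectors, one for each walk, with coordinates of size $O(1/\ell)$. It has at most $R^2$ coordinates, each with variance at most $\Lambda$. So Lem.~\ref{lem:gauss} with $\beta=\Lambda$ yields, for every $t$,
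\[
\PP\big(\max_uS_u\le t\big)\le\PP\big(\max_uY_u\le t+3\big)+\frac{C\Lambda^3}\ell .
\]
Taking $t=\sqrt{q/\pi}\,\Lambda-\sqrt\Lambda$ and recalling that $\ell=\Lambda^4$ proves \eqref{eq:lower}.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Thm.~\ref{main}}
Take $R=r_n$, so that $\mathcal N_1=\{n\}$. By Prop.~\ref{prop:extremes} with $q=1$, both $\max_\theta S_n(\theta)$ and $\max_\theta(-S_n(\theta))$ are within $\sqrt\Lambda$ of $\Lambda/\sqrt\pi$ with probability tending to one. Prop.~\ref{prop:indep} transfers this to $\delta_O(n)$ and $\delta_I(n)$, with error $C\Lambda^{9/10}$. \qed

\subsection{Proof of Thm.~\ref{limsup}}
Let $R$ run through the powers of $2$, and let $\delta$ be either $\delta_O$ or $\delta_I$. Note that $\log r_n=\Lambda+O(1)$ for $n\in\mathcal N$. By Prop.~\ref{prop:indep} and \eqref{eq:upper} with $q=2$,
\[
\PP\left(\max_{n\in\mathcal N_2}\delta(n)>\sqrt{2/\pi}\,\Lambda+C\Lambda^{9/10}\right)\le R^{-1}+2e^{-\sqrt\Lambda}.
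\]
This is summable over our values of $R$. Every large integer of the form $p_k=\lceil\pi k^2\rceil$ lies in $\mathcal N_2$ for one of them. By the Borel--Cantelli lemma, $\limsup_k\delta(p_k)/\log k\le\sqrt{2/\pi}$ almost surely. If $p_k\le n\le p_{k+1}$, then monotonicity of the cluster gives
\[
\delta_O(n)\le\delta_O(p_{k+1})+2\quad\text{and}\quad\delta_I(n)\le\delta_I(p_k)+2 .
\]
The upper bound therefore holds along all $n$.

For the lower bound, Prop.~\ref{prop:indep} and \eqref{eq:lower} with $q=2$ show that the event
\[
\left\{\max_{n\in\mathcal N_2}\delta(n)\ge\sqrt{2/\pi}\,\Lambda-C\Lambda^{9/10}\right\}
\]
has probability tending to one as $R\to\infty$. By Fatou's lemma, it almost surely occurs for infinitely many of our values of $R$. Hence $\limsup_n\delta(n)/\log r_n\ge\sqrt{2/\pi}$. \qed

\appendix

\section{Lemmas on Gaussian maxima}

The following special case of a theorem of Ding, Roy, and Zeitouni \cite[Thm.~1.2]{DRZ} was used in Prop.~\ref{prop:extremes}.

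\begin{theorem}\label{thm:DRZ}
Fix an integer $q\ge1$ and $\alpha>0$. Consider centered Gaussian vectors $(Y_u)$, indexed by $\{0,\dots,N-1\}^q$ for some $N\ge3$, such that for all $u,v$,
\[
\big|\Cov(Y_u,Y_v)-\log N+\log\max\{1,|u-v|\}\big|\le\alpha .
\]
Then the family of variables
\[
\max_uY_u-\sqrt{2q}\,\log N+\frac3{2\sqrt{2q}}\log\log N
\]
is tight.
\end{theorem}

We also used a comparison between a sum of independent vectors and a Gaussian vector. Its proof is the interpolation argument with a smoothed maximum found in \cite{C,CCK}. We include it because we need an error that involves only the largest total variance of a coordinate.

\begin{lemma}\label{lem:gauss}
Let $I$ be a finite set, and let $\xi_1,\dots,\xi_n$ be independent centered vectors in $\mathbb R^I$ with $\|\xi_k\|_\infty\le\varepsilon$. Put $S=\sum_k\xi_k$, and let $Y$ be centered Gaussian with the covariance of $S$. If $1\le\beta\le1/\varepsilon$, then for all $t$,
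\[
\PP\big(\max_iS_i\le t\big)\le\PP\big(\max_iY_i\le t+\beta^{-1}\log\#I+1\big)+C\beta^2\varepsilon\max_i\Var S_i .
\]
\end{lemma}

\begin{proof}
Let $F(x)=\beta^{-1}\log\sum_ie^{\beta x_i}$, so that $0\le F(x)-\max_ix_i\le\beta^{-1}\log\#I$. Put $t'=t+\beta^{-1}\log\#I$. Choose a smooth $g:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,t']$ and $0$ on $[t'+1,\infty)$, with its first three derivatives bounded by an absolute constant. With $f=g\circ F$, it suffices to prove that
\begin{equation}\label{eq:goal}
|\EE f(S)-\EE f(Y)|\le C\beta^2\varepsilon\max_i\Var S_i .
\end{equation}

The numbers $p_i(x)=e^{\beta(x_i-F(x))}$ form a probability vector. For $j=1,2,3$, the $j$-th derivative of $F$ in given directions is $\beta^{j-1}$ times the joint cumulant of those directions under $p(x)$. The chain rule and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{eq:third}
|D^3f(x)[v,y,y]|\le C\beta^2\|v\|_\infty\sum_ip_i(x)y_i^2 .
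\end{equation}
Also, $p_i(x+v)\le e^2p_i(x)$ whenever $\|v\|_\infty\le\varepsilon$.

Take $Y$ independent of the $\xi_k$, and let $(\xi_k')$ be a further independent copy of $(\xi_k)$. For $s\in(0,1)$, put $Z=\sqrt s\,S+\sqrt{1-s}\,Y$ and $Z^k=Z-\sqrt s\,\xi_k$. Since $Z^k$ is independent of $\xi_k$, we have $\EE\,Df(Z^k)[\xi_k]=0$. Combining this with Gaussian integration by parts in $Y$, we obtain
\[
2\frac d{ds}\EE f(Z)=\sum_k\left(\int_0^1\EE\,D^2f(Z^k+\lambda\sqrt s\,\xi_k)[\xi_k,\xi_k]\,d\lambda-\EE\,D^2f(Z)[\xi_k',\xi_k']\right).
\]
If both Hessians in the $k$-th term are evaluated at $Z^k$, that term vanishes. By \eqref{eq:third} and the bound on $p_i(x+v)$, this replacement costs at most
\[
C\beta^2\varepsilon\sum_i\EE p_i(Z^k)\Var\xi_{k,i}\le Ce^2\beta^2\varepsilon\sum_i\EE p_i(Z)\Var\xi_{k,i} .
\]
Summing over $k$ and using $\sum_ip_i(Z)=1$, we see that the derivative is $O(\beta^2\varepsilon\max_i\Var S_i)$. Integration over $s$ gives \eqref{eq:goal}.
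\end{proof}

\end{document}
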